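\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}
\title[Maps homotopic to stable maps]{The dimensions in which every map is homotopic to a stable map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed $n$-manifold and $P$ a $p$-manifold. By a theorem of Mather, $C^\infty$ stable maps $N\to P$ are dense exactly when $(n,p)$ lies in the nice dimensions. We solve the corresponding homotopy problem. Every map $N\to P$, for all such $N$ and $P$, is homotopic to a stable map if and only if $(n,p)$ is nice, or $p=7$ and $n\geq12$ is even, or $(n,p)=(22,24)$. For every other pair we construct a map of closed manifolds which is not even bordant to a stable map.
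\end{abstract}
\maketitle

\section*{Introduction}

Let $N$ and $P$ be smooth manifolds of positive dimensions $n$ and $p$, with $N$ closed. A smooth map $f:N\to P$ is \textit{stable} if every map sufficiently close to $f$ in the $C^\infty$-topology is obtained from $f$ by diffeomorphisms of $N$ and $P$. Put $k=p-n$ and define $\sigma(k)$ by
\[
\begin{array}{c|ccccc}
k & k\leq-3 & -2 & -1 & 0\leq k\leq3 & k\geq4\\ \hline
\sigma(k) & 7-k & 8 & 9 & 6k+9 & 6k+8.
\end{array}
\]
The pair $(n,p)$ is called \textit{nice} if $n<\sigma(k)$. Mather ([MaV], [MaVI]) has proved that stable maps are dense if and only if $(n,p)$ is nice. For later developments see [duPW] and [Ru].

In topology one usually needs a stable map in a given homotopy class, and not near a given map. This is a problem of eliminating singularities by large deformations. The homotopy principles of \`Elia\v{s}berg [E], Gromov [G], du Plessis [duP] and Ando ([An1], [An3]) are designed for problems of this kind. On the negative side, one knows how to use the Thom polynomial of a Boardman manifold $\Sigma^i$ which consists entirely of unstable jets (see [An3, Section 4] and the references there). Ando [An2] has even found homotopy equivalences, in large dimensions, which are not homotopic to stable maps. These obstructions do not locate the boundary of the problem. For large $k$, for instance, they require $n$ to be at least of order $k^{3/2}$.

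In this paper we give the answer for all $n$ and $p$. Bordism of maps into $P$ is understood in the unoriented bordism group $\mathfrak N_n(P)$.

\begin{theorem}
The following conditions on $(n,p)$ are equivalent.

$(1)$ Every continuous map of a closed $n$-manifold into a $p$-manifold is homotopic to a stable map.

$(2)$ Every such map is bordant to a stable map.

$(3)$ The pair $(n,p)$ is nice, or $p=7$ and $n\geq12$ is even, or $(n,p)=(22,24)$.
\end{theorem}

In view of Mather's theorem, this follows from the next two results.

\begin{theorem}
Suppose that $(n,p)$ does not satisfy $(3)$. Then there is a map $N\to P$ of closed connected manifolds of dimensions $n$ and $p$ such that every smooth map bordant to it has an unstable germ at some point.
\end{theorem}

\begin{theorem}
Let $p=7$ and $n\geq12$ be even, or let $(n,p)=(22,24)$. Then every continuous map of a closed $n$-manifold into a $p$-manifold is homotopic to a stable map.
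\end{theorem}

We know of no earlier example of a pair outside the nice dimensions which satisfies (1). For Euclidean targets we obtain the following.

\begin{corollary}
Every closed manifold of even dimension $n\neq10$ has a stable map into $\R^7$. The square of $SU(3)/SO(3)$ has none.
\end{corollary}

Two points have to be dealt with in Theorem 0.2. First, a stable map may well have singularities with moduli, provided that the moduli vary without critical points along the singular locus. We therefore count these critical points, which gives a bordism invariant of the type of an Euler characteristic. Second, the invariant has to be realized by a map between closed manifolds of the prescribed dimensions. We do this with actions of $(\Z/2)^s$, in the spirit of the restriction method for Thom polynomials in [Ri].

The two parts of Theorem 0.3 have different causes. For $p=7$ the singularities with moduli can be removed altogether. Here we use the homotopy principle of [An1] and the fact that a quadratic form of odd rank orients the line in which it takes values. This fact also underlies the work on the Chess conjecture in [Sa] and [An1, Section 7]. For $(22,24)$ the singularities with moduli form circles and are described by nets of conics. We keep these circles, and make the modulus wind monotonically along each of them.

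Sections 1 and 2 contain notations and the facts needed from Mather's theory. In Section 3 we construct the obstruction. In Section 4 we evaluate it, and in Section 5 we deduce Theorem 0.2. The case $p=7$ of Theorem 0.3 is proved in Section 6. Section 7 prepares the case $(22,24)$, which is proved in Section 8.

\section{Notations}

Manifolds are smooth and have no boundary. Cohomology has coefficients in $\Z/2$ unless others are indicated. The top Stiefel-Whitney class of a vector bundle $E$ is written $e(E)$, and $f_!$ denotes the Gysin homomorphism of $f$. Algebraic sets are real algebraic sets. A semialgebraic set has the same dimension as its Zariski closure ([BCR, Section 2.8]).

We regard $J^r(n,p)$ as the space of polynomial maps $z=z_1+\cdots+z_r:\R^n\to\R^p$, where $z_i$ is homogeneous of degree $i$. For vector bundles or representations $T$ and $\Gamma$ we set $J^r(T,\Gamma)=\bigoplus_{i=1}^r\Hom(S^iT,\Gamma)$.

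Let $Z\subset J^r(n,p)$ be an algebraic set of codimension $c$ which is invariant under changes of coordinates in the source and the target. Its fundamental class modulo $2$ ([BH]) defines a cohomology class of degree $c$ on the total space of $J^r(T,\Gamma)$, supported on the subbundle with fiber $Z$. The pull-back of this class by any section is denoted by $[Z](T,\Gamma)$. It is a universal polynomial in the Stiefel-Whitney classes of $T$ and $\Gamma$, the Thom polynomial of $Z$. We use the following standard properties ([BH], [Po]).

(T1) The class $[Z](T,\Gamma)$ can be computed in any neighborhood of the image of a section. It vanishes if a section misses $Z$. If a section meets $Z$ transversely, at points where $Z$ is a submanifold of codimension $c$, then the class is dual to the inverse image of $Z$.

(T2) Let $\{V_x\}$ be an equivariant family of linear subspaces of $J^r(n,p)$, parametrized by a product $X$ of projective spaces. Suppose that its total space maps bijectively to $Z$, apart from subsets of smaller dimension. Then $[Z]$ is the integral over $X$ of $e(J^r/V)$.

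(T3) Let $E$ and $F$ have ranks $a$ and $b$. The homomorphisms $E\to F$ of rank at most $s$ have the class
\[
\det\bigl(w_{b-s+j-i}(F-E)\bigr)_{1\leq i,j\leq a-s}
=\det\bigl(w_{a-s+j-i}(E-F)\bigr)_{1\leq i,j\leq b-s}.
\]

\section{Contact orbits}

For $z\in J^r(n,p)$ let $I(z)$ be the ideal of $\R[x_1,\dots,x_n]$ generated by the components of $z$ and by $\mm^{r+1}$, where $\mm=(x_1,\dots,x_n)$. Let $\mathcal Q(z)$ be the quotient algebra. The words \textit{orbit} and \textit{invariant} refer to the contact group, unless another group is named. This group is an irreducible algebraic group. We recall the following results of Mather ([MaIV], [MaV]).

(M1) Two jets in $J^r(n,p)$ lie in the same orbit if and only if their algebras $\mathcal Q$ are isomorphic.

(M2) Stability, that is, infinitesimal stability, of a germ $h$ is an open condition on its $(p+1)$-jet. If $h$ is stable at $0$, then for every $r$ the map $j^rh$ is transverse at $0$ to the orbit of $j^rh(0)$. The converse holds for a given $r$ if $r\geq p+1$, or if the components of $h$ generate an ideal containing $\mm^{r+1}$.

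(M3) A map of a closed manifold is stable if and only if its multigerm at every set of at most $p+1$ points with a common image is stable. For $r\geq p+1$, stability of such a multigerm means that the multijet extension is transverse there to the manifold of multijets with the given orbits and a common target.

Let $m\leq n$. Let $O\subset J^r(n,n+k)$ be the Zariski open set on which the last $n-m$ components have an invertible Jacobian matrix with respect to the last $n-m$ variables. Equating these components to zero and eliminating these variables, we obtain a regular submersion
\begin{equation}
\rho:O\longrightarrow J^r(m,m+k),\qquad \mathcal Q(\rho(z))\cong\mathcal Q(z).
\end{equation}
For an invariant set $Y\subset J^r(m,m+k)$, let $Y_{(n)}\subset J^r(n,n+k)$ consist of the jets whose algebra is that of a jet of $Y$. Then $Y_{(n)}\cap O=\rho^{-1}(Y)$, and every jet of $Y_{(n)}$ can be moved into $O$ by linear changes of coordinates. Hence the passage from $Y$ to $Y_{(n)}$ preserves codimensions, submanifolds and orbits.

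An open invariant subset of $J^r(n,p)$ is said to be \textit{of finite type} if it is the union of finitely many orbits and an invariant semialgebraic set of codimension greater than $n$. The multijet transversality theorem and (M3) give the following.

\begin{lemma}
Let $r\geq p+1$ and let $\Omega\subset J^r(n,p)$ be of finite type. Then the maps in a residual subset of $C^\infty(N,P)$ have stable multigerms at all sets of at most $p+1$ points which have a common image and whose $r$-jets lie in $\Omega$.
\end{lemma}

A \textit{net} on a three-dimensional space $K$ is a three-dimensional subspace $A$ of $S^2K^*$. Nets form a Grassmannian of dimension $9$. We say that $A$ \textit{has a syzygy} if the multiplication $K^*\otimes A\to S^3K^*$ is not injective.

\begin{lemma}
The nets with a syzygy form a set of codimension at least $2$.
\end{lemma}

\begin{proof}
Write a syzygy as $\sum_{i=1}^sl_iq_i=0$ with independent $l_i\in K^*$ and independent $q_i\in A$. Then $s=2$ or $3$. If $s=2$, then $\langle q_1,q_2\rangle=l\cdot\langle l_1,l_2\rangle$ for a linear form $l$, and $A$ depends on $2+2+3$ parameters. If $s=3$, we may take $l_i=x_i$. Exactness of the Koszul complex shows that $(q_1,q_2,q_3)$ is the vector product $x\times Mx$ for a matrix $M$. The net does not change if $M$ is rescaled or a scalar matrix is added to it. So it again depends on at most $7$ parameters.
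\end{proof}

\section{Obstruction from moduli}

An invariant algebraic set $Y\subset J^r(m,m+k)$ of codimension $c\geq m$ is called \textit{modal} if all its orbits have codimension greater than $c$. A \textit{regular part} of $Y$ is an invariant semialgebraic set $Y^\circ$, open in $Y$, which is a submanifold of codimension $c$ and in which all orbits have the same codimension $\mu\geq1$. The normal spaces of the orbits in $Y^\circ$ form a vector bundle $\Lambda$ of rank $\mu$. If $Y$ is irreducible, then its nonsingular points with orbits of maximal dimension form a regular part, whose complement in $Y$ has smaller dimension.

A \textit{family} consists of a smooth fiber bundle $\pi:N\to B$ with closed connected base and closed connected fiber of dimension $m$, and a vector bundle $\gamma$ of rank $m+k$ over $B$. We write $\tau$ for the tangent bundle along the fibers, and also $\gamma$ for $\pi^*\gamma$. Let $P$ be the projective bundle $P(\gamma\oplus\R)$, which contains $\gamma$ as an open subset. It is a closed manifold of dimension $\dim N+k$. A section $F$ of $\pi^*\gamma$ defines a map
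\[
f:N\longrightarrow P,\qquad\text{locally}\quad f(x,b)=(F(x,b),b).
\]
In these local coordinates the jets of $f$ lie in $O$, and $\rho\circ j^rf$ is the jet $j^r_\pi F$ of $F$ along the fibers. We call a modal set $Y$ \textit{odd} if there is a family with $\dim N=c$ and
\[
\langle[Y](\tau,\gamma),[N]\rangle=1.
\]

\begin{theorem}
Let $Y\subset J^r(m,m+k)$ be modal of codimension $c$, and let $d\geq0$ be even. The conclusion of Theorem $0.2$ holds for $(n,n+k)$ in each of the following cases.

$(\mathrm a)$ $Y$ is odd and $n=c+d$.

$(\mathrm b)$ $n=c+1+d$, and there are a regular part $Y^\circ$ with $\mu=1$, a family with $\dim N=c+1$, and a section $F$ with these properties: $j^r_\pi F$ meets $Y$ only in $Y^\circ$, and transversely, along a closed curve $S$; $TS\cap\tau=0$; and $\langle w_1(\Lambda),[S]\rangle=1$.
\end{theorem}

\begin{proof}
In case (a), the irreducible components of $Y$ are invariant, and one of those of codimension $c$ is odd. So we may assume that $Y$ is irreducible, and take the regular part described above. For a generic $F$, the section $j^r_\pi F$ then meets $Y$ only in $Y^\circ$, and transversely, along a set $S$ with an odd number of points.

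In both cases put $L=(\R P^2)^{d/2}$ and $g=f\times\mathrm{id}_L:N\times L\to P\times L$. Note that $w_j(L)\neq0$ for $0\leq j\leq d$. We construct an algebraic set of unstable jets which $g$ cannot avoid.

Let $U\subset J^{r+1}(n,n+k)$ consist of the jets of germs $h$ for which $j^rh$ is not transverse at $0$ to the orbit of $j^rh(0)$. This is a rank condition on a matrix with polynomial entries, so $U$ is algebraic. By (M2), no stable germ has its jet in $U$.

Let $\mathcal T\subset J^{r+1}(n,n+k)$ consist of the jets of germs $h$ such that $j^rh(0)\in Y^\circ_{(n)}$, the map $j^rh$ is transverse to $Y^\circ_{(n)}$ at $0$, and $dh$ is injective on the tangent space $E$ of $(j^rh)^{-1}(Y^\circ_{(n)})$ at $0$. The set $\mathcal T$ is open in the inverse image of $Y^\circ_{(n)}$, and hence is a semialgebraic submanifold of codimension $c$. The spaces $E$ form a bundle of rank $n-c$ over $\mathcal T$. The derivative of $j^rh$ induces a homomorphism
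\[
\delta:E\longrightarrow\Lambda\qquad\text{over }\mathcal T,
\]
and $U\cap\mathcal T$ is the set where $\delta$ is not surjective.

We claim that $\delta$ is transverse to the strata of constant rank. Let $h$ represent a point of $\mathcal T$. Since $h$ immerses $(j^rh)^{-1}(Y^\circ_{(n)})$, there are coordinates $(x,u)\in\R^c\times\R^{n-c}$ and coordinates in the target such that this submanifold is $\{x=0\}$ and $h(x,u)=(H(x,u),u)$. Let $\varphi_1,\dots,\varphi_{n-c}\in J^r(c,c+k)$ be tangent to $Y^\circ_{(c)}$ at the jet of $H(\cdot,0)$, and add $\sum u_i\varphi_i(x)$ to $H$. This changes neither $H(\cdot,0)$ nor $dh(0)$. It adds $\varphi_i$ to the derivative of $j^r_xH$ with respect to $u_i$ at the origin, and leaves the derivatives with respect to $x$ as they were. So the jet stays in $\mathcal T$, the space $E$ is unchanged, and an arbitrary linear map is added to $\delta$. This proves the claim.

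Put $j=\max(n-c-\mu+1,0)$. By the claim and (T3), the set $U\cap\mathcal T$ has codimension $j$ in $\mathcal T$ and is dual to $w_j(E-\Lambda)$. Let $Z$ be its Zariski closure. Then $Z$ has codimension $c+j$ and is invariant under changes of coordinates. Since $U$ and $Y$ are algebraic, we have
\begin{equation}
Z\subset U,\qquad Z\cap\mathcal T=U\cap\mathcal T,
\end{equation}
and a jet of $Z$ which lies over $O$ lies over $\rho^{-1}(Y)$.

It follows that $j^{r+1}g$ can meet $Z$ only along $S\times L$. There it lies in $\mathcal T$ and is transverse to $\mathcal T$. As $Y^\circ$ is open in $Y$, the set $Z$ coincides with $U\cap\mathcal T$ near these jets. If $i$ denotes the inclusion of $S\times L$, then (T1) gives
\begin{equation}
[Z]\bigl(T(N\times L),g^*T(P\times L)\bigr)=i_!\,w_j\bigl(T(S\times L)-\Lambda\bigr).
\end{equation}
We apply $g_!$ to this class. In case (a) we have $j\leq d$, and $\Lambda$ is trivial on $S\times L$. The result is the product of the class of a point of $P$ with $w_j(L)$, which is not zero. In case (b) we have $j=d+1$. The result is a class of top degree, with value $\langle w_1(\Lambda),[S]\rangle\langle w_d(L),[L]\rangle=1$.

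Thus $\langle[Z]\cdot g^*a,[N\times L]\rangle\neq0$ for some $a\in H^*(P\times L)$. This is a sum of characteristic numbers of $g$, and depends only on its bordism class ([CF, Section 17]). Hence the jet extension of every smooth map bordant to $g$ meets $Z$, and so meets $U$.
\end{proof}

\section{Lemmas}

Let $G$ be a group of the form $(\Z/2)^s$. We identify its characters with the linear forms in the polynomial ring $H^*(BG)$. The letters $t_i$, $y_i$ and $q$ denote independent characters, unless they are specified otherwise.

\begin{lemma}
Let $G$ act on a closed connected $m$-manifold $M$ with finitely many fixed points, and let $\Gamma$ be a representation of $G$ of dimension $m+k$. Let $\Phi$ be a homogeneous polynomial in the Stiefel-Whitney classes of two bundles. If
\begin{equation}
\sum_{x\in M^G}\frac{\Phi(T_xM,\Gamma)}{e(T_xM)}\neq0,
\end{equation}
then there is a family with $\dim N=\deg\Phi$ and $\langle\Phi(\tau,\gamma),[N]\rangle=1$.
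\end{lemma}

\begin{proof}
By the localization theorem ([tD, Chapter III]), the sum is the integral of $\Phi$ along the fibers of $EG\times_GM\to BG$. A nonzero homogeneous element of $H^*(BG)$ has value $1$ on a suitable product $B\subset BG$ of real projective spaces. Restrict the bundles with fibers $M$ and $\Gamma$ to $B$.
\end{proof}

We let $G$ act on $\R P^m$ with weights $0,t_1,\dots,t_m$ on the homogeneous coordinates. The fixed points are denoted by $x_0,\dots,x_m$ and their tangent spaces by $T_0,\dots,T_m$. The weights of $T_0$ are $t_1,\dots,t_m$. For $i\geq1$, those of $T_i$ are $t_i$ and $t_i+t_j$ $(j\neq i)$.

Let $Y(m,s)\subset J^2(m,m+k)$ be defined by the conditions that $z_1=0$ and that the components of $z_2$ span a space of dimension at most $s$. With $m'=m(m+1)/2$, its codimension is $m(m+k)+(m+k-s)(m'-s)$.

\begin{lemma}
The following sets are modal and odd:
\[
\begin{array}{c|cccc}
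 & Y(3,3) & Y(4,6) & Y(4,7) & Y(4,8)\\ \hline
k & k\geq0 & 2 & 3 & k\geq4\\
c & 6k+9 & 24 & 28 & 6k+8.
\end{array}
\]
\end{lemma}

\begin{proof}
The span of the components of $z_2$ is determined by the orbit of $z$ up to $PGL(m)$. In each case $\dim\Gr_s(\R^{m'})=s(m'-s)>m^2-1$. So the sets are modal.

Their class is $e(\Hom(T,\Gamma))\Delta$, where $\Delta$ is the determinant in (T3) for $S^2T\to\Gamma$. Take $M=\R P^m$, and let $\Gamma$ have the weights
\begin{equation}
t_1+t_2,\quad t_{m-1}+t_m,\quad y_1,\ \dots,\ y_{m+k-2}.
\end{equation}
Each $T_i$ with $i\geq1$ has a weight in common with $\Gamma$, so that $e(\Hom(T_i,\Gamma))=0$. On the other hand $e(\Hom(T_0,\Gamma))\neq0$. If we put all $t_i=0$, then $\Delta$ becomes a Schur polynomial in the $y_i$, in which $(y_1\cdots y_{m+k-s})^{m'-s}$ has coefficient $1$. Hence exactly one term of (4.1) is nonzero.
\end{proof}

\begin{lemma}
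For $k=1$ there is an odd modal set of codimension $16$.
\end{lemma}

\begin{proof}
Let $Y\subset J^3(3,4)$ consist of the jets $z$ over $Y(3,3)$ with $\dim\mathcal Q(z)\geq8$. It is invariant and algebraic. Consider the manifold of pairs $(\lambda,z)$, where $\lambda$ is a line in $\Gamma^*$, $z_1=0$ and $\lambda\circ z_2=0$. It maps onto the set of jets over $Y(3,3)$, which has codimension $15$. Outside a subset of codimension $4$, the components of $z_2$ span a net and $\lambda$ is determined by $z$. On this manifold we have the homomorphism of bundles of rank $10$
\[
(T^*\otimes\Gamma^*/\lambda)\oplus\lambda\longrightarrow S^3T^*,\qquad
(\xi\otimes\eta,\eta')\longmapsto\xi\cdot(\eta\circ z_2)+\eta'\circ z_3.
\]
Where $z_2$ spans a net, its determinant vanishes exactly when $z\in Y$. The determinant is linear in $z_3$, and is a nonzero linear form if the net has no syzygy. By Lemma 2.2, therefore, $Y$ has codimension $16$ and is, apart from a smaller set, a bundle over an open set of nets. Since $9>\dim PGL(3)$, it is modal.

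The determinant is a section of a line bundle whose first Stiefel-Whitney class is
\[
10w_1(T)+3w_1(T)+3\bigl(w_1(\Gamma)+w_1(\lambda)\bigr)+w_1(\lambda)=w_1(T)+w_1(\Gamma).
\]
This section is transverse to zero outside a set of codimension $2$. Thus
\[
[Y]=(w_1(T)+w_1(\Gamma))\,[Y(3,3)].
\]
With $M=\R P^3$ and the weights (4.2), the new factor at $x_0$ is $t_2+y_1+y_2\neq0$. So (4.1) again has exactly one nonzero term.
\end{proof}

\begin{lemma}
For $k=0$ there is an odd modal set of codimension $10$.
\end{lemma}

\begin{proof}
Let $Y\subset J^3(3,3)$ consist of the jets for which there are a complex plane $K$ in the source and a complex line $\ell$ in the target such that
\[
z_1|K=0,\qquad\operatorname{Im}z_1\subset\ell,\qquad z_2(K)\subset\ell.
\]
This is an invariant algebraic set. Its part of kernel rank $2$ is $\Sigma^{2,2}$, of codimension $10$, where $K$ and $\ell$ are real and unique. Its part of kernel rank $3$ has codimension at least $9+6-4=11$. Under (2.1), a generic jet of $\Sigma^{2,2}$ becomes a pencil of binary cubics. Since $\dim\Gr_2(\R^4)>\dim PGL(2)$, the set $Y$ is modal. By (T2),
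\[
[Y]=\int_{P(T^*)\times P(\Gamma)}
e\bigl(\Hom(T,\Gamma)/\Hom(T/K,\ell)\bigr)\,e\bigl(\Hom(S^2K,\Gamma/\ell)\bigr).
\]

Take $M=\R P^3$. Put $w=t_1+t_2+t_3$, and let $\Gamma$ have the weights $y_i=w+t_i$. For $i\geq1$ there is an equivariant linear map $T_i\to\Gamma$ of rank $2$. It is not in $Y$, so $[Y](T_i,\Gamma)=0$. For $T_0$ we evaluate the integral by localization. If $T_0/K$ has weight $t_i$, then $S^2K$ has weights $0,0,y_i$. So only the line $\ell$ of weight $y_i$ contributes. With $\{i,a,b\}=\{1,2,3\}$, its contribution is
\[
\frac{e(\Hom(T_0,\Gamma))}{w}\cdot
\frac{y_a^2y_b^2(y_a+y_i)(y_b+y_i)}{(t_a+t_i)(t_b+t_i)(y_a+y_i)(y_b+y_i)}
=\frac{e(\Hom(T_0,\Gamma))}{w}\,y_ay_b.
\]
The three contributions have a nonzero sum, because $e(\Hom(T_0,\Gamma))\neq0$ and $y_1y_2+y_2y_3+y_3y_1=y_1^2+y_1y_2+y_2^2\neq0$.
\end{proof}

\begin{lemma}
For $(n,p)=(8,6)$ and $(10,7)$, the jets of rank at most $p-2$ form an odd modal set of codimension $n$ in $J^2(n,p)$.
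\end{lemma}

\begin{proof}
A generic jet of this set reduces to a pencil of quadrics in $i=n/2$ variables. Such pencils depend on $16$ and $26$ parameters respectively, while $PGL(i)$ has dimension $15$ and $24$. So the set is modal. Let $B$ be a point. By (T3) the class is then $w_i^2+w_{i-1}w_{i+1}$, in the classes of $TN$. For $n=8$ take the quaternionic projective plane, which has $w=1+u+u^2$ with $u^2\neq0$. For $n=10$ take $W\times W$, where $W=SU(3)/SO(3)$ has $w=1+w_2+w_3$ and $w_2w_3\neq0$. On $W\times W$ we have $w_5^2=0$ and $w_4w_6\neq0$.
\end{proof}

We turn to families of functions, for which $k=1-m$ and $\gamma$ is a line bundle. Among the jets $z\in J^4(m,1)$ with $z_1=0$ we consider two invariant algebraic sets:

$C_m$: the Hessian of $z$ has corank at least $3$;

$X_m$: the kernel of the Hessian contains a complex plane on which $z_3$ vanishes.

\noindent The set $C_m$ has codimension $m+6$. It is modal, because the restriction of $z_3$ to the kernel is a ternary cubic and $10>\dim GL(3)$. The part of $X_m$ of corank $2$ is the Boardman manifold $\Sigma^{m,2,2}$, of codimension $m+7$. The rest has codimension at least $m+8$, since reducible ternary cubics have codimension $2$. By the splitting lemma, a jet of $\Sigma^{m,2,2}$ is the sum of a nondegenerate quadratic form and a binary quartic on the kernel $K$ of the Hessian. Since $5>\dim GL(2)$, the set $X_m$ is modal.

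A binary quartic with at least three distinct complex roots has a finite stabilizer in $GL(2)$. The jets with such quartics form a regular part $X_m^\circ$ with $\mu=1$, and on it $\Lambda\cong\Hom(S^4K,\gamma)/\operatorname{End}(K)$. Hence
\begin{equation}
w_1(\Lambda)=10w_1(K)+5w_1(\gamma)=w_1(\gamma).
\end{equation}

\begin{lemma}
$(1)$ $C_m$ is odd for all odd $m\geq3$.

$(2)$ $X_m$ is odd for all $m\geq2$.

$(3)$ $X_m$ satisfies the hypothesis of Theorem $3.1$ $(\mathrm b)$ for all even $m\geq2$.
\end{lemma}

\begin{proof}
Let $q$ be the weight of $\Gamma$. First let $m=2$. Then $X_2$ is given by $z_1=z_2=z_3=0$. If $T$ has weights $a,b$, its class is $q^2(q+a+b)(q+a)^3(q+b)^3$. For $M=\R P^2$ the sum (4.1) is
\[
q^2(q+t_1)(q+t_2)(q+t_1+t_2)(q^2+t_1^2+t_1t_2+t_2^2)\neq0.
\]
This proves (2) for $m=2$. Applying Lemma 4.1 to $w_1(\Gamma)[X_2]$, we also obtain a family with $\dim N=10$ in which the curve $S$ of a generic $F$ satisfies $\langle w_1(\gamma),[S]\rangle=1$. The quartics with at most two distinct roots have codimension $2$, so the jets along $S$ lie in $X_2^\circ$. A vector $v\in TS\cap\tau$ satisfies $\partial_vz_4=0$, because $z_3$ vanishes along $S$. Since $z_4$ has more than one root, $v=0$. With (4.3), this proves (3) for $m=2$.

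Next let $m=3$, and let $T$ have weights $a_1,a_2,a_3$. Put
\[
\Psi(T)=q^2\prod_i(q+a_i)\prod_{i<j}(q+a_i+a_j).
\]
Then $[C_3]=q\Psi$. By (T2), applied to the planes in $T$, we have $[X_3]=\Psi R$ with
\[
R(T)=\sum_i\prod_{j\neq i}\frac{(q+a_j)^2}{a_i+a_j}=\sum_{i<j}(q+a_i)(q+a_j).
\]
Set $q=t_1+t_2+t_3$, and let $M$ be the blow-up of $\R P^3$ along the line through $x_1$ and $x_2$. Its fixed points are $x_0$, $x_3$ and four points of the exceptional divisor. At each of these four points the weights include $t_3$ and $t_1+t_2$, so that $\Psi=0$. At $x_0$ and at $x_3$ the weights form a basis of $\langle t_1,t_2,t_3\rangle$ with sum $q$. Hence $\Psi(T_0)=\Psi(T_3)=q^2\prod_{\chi\neq0,q}(q+\chi)\neq0$. Up to nonzero factors, the sums (4.1) for $C_3$ and $X_3$ are therefore
\[
\frac1{e(T_0)}+\frac1{e(T_3)}\qquad\text{and}\qquad
\frac{R(T_0)}{e(T_0)}+\frac{R(T_3)}{e(T_3)}.
\]
Now $t_1$ divides $e(T_0)$ but not $e(T_3)$, and $R(T_0)\equiv t_2^2+t_2t_3+t_3^2$ modulo $t_1$. So both sums have a pole along $t_1=0$, and are not zero. This proves (1) and (2) for $m=3$.

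Finally we pass from $m$ to $m+2$. Give $\gamma$ a metric. On the bundle $P(\R^2\oplus\gamma)$ of projective planes over $B$, consider the function with values in $\gamma$
\[
h([s_0:s_1:v])=\frac{s_0v}{s_0^2+s_1^2+|v|^2}.
\]
On each fiber it has three critical points, all nondegenerate. Put
\[
N'=N\times_BP(\R^2\oplus\gamma),\qquad F'=F+h.
\]
The vanishing of the derivative of $h$ along the fibers cuts out transversely a threefold covering of $N$ in $N'$. At its points, $F'$ is the sum of $F$ and a nondegenerate quadratic form in two new variables, up to a function on $B$. So the kernel of the Hessian, the cubic on it and the residual quartic are those of $F$. It follows that $j^4_\pi F'$ meets $C_{m+2}$, or $X_{m+2}$, transversely along a threefold covering $S'$ of the corresponding locus $S$ of $F$. If $S$ is finite, the parity of the number of points is preserved. If $S$ is the curve in (3), then $S'$ has the same properties as $S$, by (4.3).
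\end{proof}

\section{Proof of Theorem 0.2}

\begin{proof}[Proof of Theorem 0.2]
Let first $k\geq0$. Lemmas 4.2, 4.3 and 4.4 provide odd modal sets of the following codimensions.
\[
\begin{array}{c|ccccc}
k & 0 & 1 & 2 & 3 & k\geq4\\ \hline
c & 9,\ 10 & 15,\ 16 & 21,\ 24 & 27,\ 28 & 6k+8,\ 6k+9.
\end{array}
\]
Every $n\geq\sigma(k)$ exceeds one of these numbers by an even integer $d\geq0$, with the single exception of $n=22$ for $k=2$. So Theorem 3.1 (a) applies.

Let $k<0$, and put $m=n-p+1\geq2$. By Theorem 3.1, Lemma 4.6 (2) covers all even $p\geq8$. Lemma 4.6 (1) covers all odd $p\geq7$ when $m$ is odd, and Lemma 4.6 (3) covers all odd $p\geq9$ when $m$ is even. The remaining pairs which are not nice are $(8,6)$ and the pairs $(n,7)$ with $n\geq10$ even. Lemma 4.5 covers $(8,6)$ and $(10,7)$, and the others satisfy (3) of Theorem 0.1.
\end{proof}

\section{Proof of Theorem 0.3 for $p=7$}

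For $m=n-p+1$, let $\Omega^{m,2}$ consist of the regular jets and the jets of rank $p-1$ whose intrinsic Hessian has corank at most $2$. We use the following case of [An1, Theorem 0.1].

\begin{theorem}[Ando]
Let $n\geq p\geq2$. Every continuous section of $\Omega^{m,2}(N,P)$ over $N$ is homotopic, through such sections, to the jet extension of a smooth map.
\end{theorem}

\begin{proposition}
Let $\Sigma$ be a closed manifold of dimension $6$. Let $K$ be a vector bundle of even rank $m\geq4$ and $Q$ a line bundle over $\Sigma$. Then $\Hom(S^2K,Q)$ has a section whose corank is everywhere at most $2$.
\end{proposition}

\begin{proof}
Let $V$ be the space of quadratic forms on $\R^m$, and $V_i$ the open set of forms of corank at most $i$. The complements of $V_2$ and $V_3$ have codimensions $6$ and $10$. Hence $V_2$ is $4$-connected, and
\[
\pi_5(V_2)\cong H_6(V,V_2;\Z)\cong H_6(V_3,V_2;\Z).
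\]
The closed submanifold $V_3\setminus V_2$ of $V_3$ consists of the forms of rank $m-3$. This rank is odd, so their signature is never zero. By excision we obtain a decomposition $\pi_5(V_2)=\Pi_+\oplus\Pi_-$ according to the sign of the signature. In the structure group $O(m)\times O(1)$, the first factor preserves both summands, and $-1\in O(1)$ interchanges them.

The only obstruction to the required section is a class $o\in H^6(\Sigma;\Pi)$, where $\Pi$ is the local system with fiber $\pi_5(V_2)$. Let $\widetilde\Sigma\to\Sigma$ be the double covering formed by the unit vectors of $Q$. We have just seen that $\Pi$ is the direct image of a local system $\Pi_+$ on $\widetilde\Sigma$. The resulting isomorphism $H^6(\Sigma;\Pi)\cong H^6(\widetilde\Sigma;\Pi_+)$ is the pull-back followed by the projection onto $\Pi_+$. In particular the pull-back is injective. Over $\widetilde\Sigma$ the bundle $Q$ is trivial, and a metric on $K$ is a section of corank $0$. Hence $o=0$.
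\end{proof}

\begin{proof}[Proof of Theorem 0.3 for $p=7$]
The jets of rank at most $5$ have codimension $2(n-5)$, which exceeds $n$. So the given homotopy class contains a generic map $f$ of rank at least $6$, whose singular set is a closed $6$-manifold $\Sigma$. Over $\Sigma$, the kernel $K$ of $df$ has the even rank $m=n-6$, and the cokernel $Q$ is a line bundle. Take a section as in Proposition 6.2, and extend it to a section $H$ of $\Hom(S^2TN,f^*TP)$ over $N$. Split the jet bundle by means of Riemannian metrics. Then $(f,df,H,0,\dots)$ is a section of $\Omega^{m,2}(N,P)$. By Theorem 6.1, $f$ is homotopic to a map $g$ with all jets in $\Omega^{m,2}$.

By (2.1), the singular jets in $\Omega^{m,2}$ reduce to functions of $m$ variables with Hessian of corank at most $2$. Outside a set of codimension $m+7=n+1$, these are simple singularities with Milnor number at most $7$ ([AGV, Sections 15 and 16]). So $\Omega^{m,2}$ is of finite type. By Lemma 2.1 and (M3), a small perturbation of $g$ is stable.
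\end{proof}

Corollary 0.4 follows, because $(n,7)$ is nice for $n\leq8$, and because the obstruction in Lemma 4.5 is nonzero for maps $W\times W\to\R^7$.

\section{Nets of conics and the jets of $J^r(22,24)$}

A jet of kernel rank $3$ in $J^2(22,24)$ has a kernel $K$ of dimension $3$, a cokernel $Q$ of dimension $5$, and a second intrinsic derivative $b:S^2K\to Q$. Let $Y$ consist of the jets of kernel rank at least $4$ and those of kernel rank $3$ with $\operatorname{rank}b\leq3$. This is the algebraic set $\{z\in J^2(22,24):\dim\mathcal Q(z)\geq7\}$. The jets of kernel rank $3$ with $\operatorname{rank}b=3$ form a submanifold $Y'$ of codimension $21$, and the image of $b^*$ is then a net on $K$. The set $Y\setminus Y'$ has codimension $24$. Let $\Omega$ denote the complement of $Y$, and also its inverse image in $J^r(22,24)$.

\begin{lemma}
For $r\geq25$ the set $\Omega$ is of finite type.
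\end{lemma}

\begin{proof}
The real points of a complex orbit form finitely many real orbits, so we may work over $\mathbf C$. By (2.1) we consider jets in $J^r(i,i+2)$ with zero linear part, where $i\leq3$. We show that, outside a set of codimension $23$, their ideals $I$ fall into finitely many classes. Codimensions are counted in $J^r(i,i+2)$, degree by degree: when the terms of lower degree are fixed, those of the next degree in each component are free. In every normal form below, the nonzero ones among the constants $\alpha,\beta,\varepsilon$ can be made equal to $1$ by rescaling the variables. Let $I_2$ be the span of the quadratic parts. The case $i\leq1$ is clear.

\textit{Case $i=2$.} There are four components, and the case has codimension $8$. If $I_2$ contains a nondegenerate form, then we may assume $xy\in I$, and $I$ is $(xy,x^a,y^b)$ or $(xy,x^a+y^b)$. Otherwise $I_2=0$ or $I_2=\langle x^2\rangle$.

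The condition $I_2=0$ has codimension $20$. Outside codimension $23$, the cubic parts span either all cubics or a hyperplane without a common root. Such a hyperplane generates $\mm^4$, and there are finitely many up to $GL(2)$.

The condition $I_2=\langle x^2\rangle$, for some linear form $x$, has codimension $15$. Three components may be taken of order at least $3$. Let $V\subset\langle xy^2,y^3\rangle$ be the span of their cubic parts modulo $x^2$.

(i) If $V\not\subset\langle xy^2\rangle$, then $I$ is $(x^2)+\mm^3$ or $(x^2,y^3)$ in suitable coordinates.

(ii) The condition $V=0$ has codimension $21$. Outside codimension $23$, the quartic parts of the three components span $\langle xy^3,y^4\rangle$, and $I=(x^2+\alpha y^3)+\mm^4$.

(iii) The condition $V=\langle xy^2\rangle$ has codimension $18$. Two components have initial forms $x^2$ and $xy^2$, and the other two reduce to series in $y$ of order at least $4$. If one of them has order $4$, then $I=(x^2+\alpha y^3,xy^2)+\mm^4$. Otherwise the codimension is $20$. After adding a multiple of $y^2$ to $x$ we then have
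\[
I+\mm^5=(x^2+\alpha y^3+\beta y^4,\ xy^2)+\mm^5.
\]
Here $\mm^5\subset I$, unless $\alpha$ and the coefficients of $y^5$ in the two series all vanish. This has codimension $23$.

\textit{Case $i=3$.} There are five components, and $\dim I_2$ is $5$ or $4$, in codimension $15$ or $17$. Let $D$ be the annihilator of $I_2$ among the quadratic forms in the dual variables $\xi,\eta,\zeta$. Conics and pencils of conics have finitely many projective types. So we may assume $\mm^3\not\subset I$. Then some nonzero cubic has all its partial derivatives in $D$. It involves at most two variables, so either it is a cube or $D$ is a pencil of binary forms. In both cases $D$ contains a square, say $\zeta^2$.

If $D=\langle\zeta^2\rangle$, then in suitable coordinates the generators are
\[
x^2+a(z),\quad xy+b(z),\quad y^2+c(z),\quad xz,\quad yz.
\]
If $a,b,c$ are not all zero and $s$ is their least order, then $z^{s+1}\in I$. The algebra is then determined by $s$ and by the rank of the binary quadratic form given by the coefficients of $z^s$.

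If $\dim D=2$, there are four types of pencils. We claim that outside codimension $23$ the ideal $I$ is generated by $\mm^4$ and the polynomials in the last column.
\[
\begin{array}{l|c|l}
D & \text{codim} & \\ \hline
\langle\zeta^2,\xi\eta\rangle & 19 & x^2+\alpha z^3,\ y^2+\beta z^3,\ xz,\ yz\\
\langle\zeta^2,\xi^2+2\eta\zeta\rangle & 20 & xy+\alpha z^3,\ y^2+\beta z^3,\ xz,\ x^2-yz\\
\langle\zeta^2,\eta^2\rangle & 21 & x^2+\alpha z^3,\ xy+\beta z^3,\ xz,\ yz,\ y^3+\varepsilon z^3\\
\langle\zeta^2,\eta\zeta\rangle & 22 & x^2+\alpha yz^2,\ xy,\ xz,\ y^2,\ z^3
\end{array}
\]
We take the fifth component to be of order at least $3$.

In the first two rows, $z^3$ spans the cubics modulo $(I_2)$, and $z^4$ spans the quartics. Since $\mm^3\not\subset I$, the fifth component reduces to order at least $4$. This raises the codimensions to $20$ and $21$. Adding multiples of $z^2$ to $x$ and $y$ gives the stated generators modulo $\mm^4$. We have $\mm^4\subset I$ if the fifth component contains $z^4$, or if $\alpha\neq0$, or, in the first row, if $\beta\neq0$. To see the last two assertions, multiply the corresponding generator by $z$. So the exceptions have codimension $23$.

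In the third row, $y^3$ and $z^3$ span the cubics modulo $(I_2)$. Outside codimension $23$, the fifth component has the cubic part $y^3+\varepsilon z^3$, possibly after interchanging $y$ and $z$. The same substitutions give the stated generators. We have $\mm^4\subset I$ unless $\alpha=\varepsilon=0$, which has codimension $23$.

In the last row only a generic jet matters. The cubics modulo $(I_2)$ are spanned by $yz^2$ and $z^3$. After adding a multiple of $y$ to $z$, the fifth component has the cubic part $z^3$, and so $\mm^4\subset I$. Adding multiples of $z^2$ and $yz$ to $x$, and of $z^2$ to $y$, removes the cubic terms from the generators beginning with $xy$, $xz$ and $y^2$.
\end{proof}

\begin{lemma}
Let $N$ and $P$ have dimensions $22$ and $24$, where $N$ need not be compact. A section of $\Omega(N,P)\subset J^2(N,P)$ which is holonomic near a closed set is homotopic, relative to this set and through sections of $\Omega(N,P)$, to a holonomic section.
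\end{lemma}

\begin{proof}
By Gromov's convex integration theorem ([G, 2.4.3], see also [Sp]), this holds for every open relation which is ample. For ampleness it is enough that each principal subspace $\{z+\xi^2\otimes v:v\in\R^{24}\}$, where $\xi$ is a covector, either lies in $Y$, or misses $Y$, or meets $Y$ in an affine subspace of codimension at least $2$.

The $1$-jet is constant on a principal subspace. So we may assume that the kernel rank is $3$ and that $\xi|K\neq0$. Then $b$ is constant on the hyperplane $\operatorname{Ker}\xi^2\subset S^2K$, and its value on a complementary vector runs through $Q$. Let $Q_0$ be the image of this hyperplane. If $\dim Q_0\leq2$, the subspace lies in $Y$. If $\dim Q_0\geq4$, it misses $Y$. If $\dim Q_0=3$, it meets $Y$ where the variable value lies in $Q_0$. This is an affine subspace of codimension $2$.
\end{proof}

The next lemma uses a Weierstrass form for nets of conics. For the classification of nets see [W].

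\begin{lemma}
Every loop in the Grassmannian of nets on $\R^3$ is freely homotopic to a smooth loop which is everywhere transverse to the $GL(3)$-orbits and contains no net with a syzygy.
\end{lemma}

\begin{proof}
Consider the nets
\[
A(\alpha,\beta)=\langle x^2+\beta z^2,\ y^2+xz+\alpha z^2,\ yz\rangle,\qquad(\alpha,\beta)\in\R^2.
\]
We first show that $A$ is transverse to the orbit at $(0,0)$. A tangent vector at $A(0,0)$ is a triple of quadratic forms modulo $A(0,0)$, that is, a triple in $\langle xy,xz,z^2\rangle$. The derivatives with respect to $\alpha$ and $\beta$ are $(0,z^2,0)$ and $(z^2,0,0)$. The vector fields $x\partial_x$, $y\partial_x$, $z\partial_x$, $z\partial_y$, $x\partial_z$, $x\partial_y$, $y\partial_z$ give
\begin{gather*}
(0,xz,0),\quad(2xy,0,0),\quad(2xz,z^2,0),\quad(0,0,z^2),\\
(0,0,xy),\quad(0,2xy,xz),\quad(0,xy,-xz).
\end{gather*}
These nine vectors are independent.

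The substitution $(x,y,z)\mapsto(x,sy,s^2z)$ takes $A(\alpha,\beta)$ to $A(s^2\alpha,s^4\beta)$. Hence $A$ is transverse to the orbits at every point of $\R^2$, and it maps the vector $\alpha\partial_\alpha+2\beta\partial_\beta$ to a vector tangent to an orbit. This vector is transverse to the unit circle. So the loop $A_\theta=A(\cos\theta,\sin\theta)$ is transverse to the orbits.

Let $R_\varphi$ be the rotation of the $(x,z)$-plane through the angle $\varphi$. The rotation $R_\pi$ fixes the first two generators of $A(\alpha,\beta)$ and changes the sign of the third. Hence $R_{\theta/2}A_\theta$, $0\leq\theta\leq2\pi$, is also a smooth loop transverse to the orbits. The tautological bundle is orientable along the first loop and not along the second. Since the Grassmannian has fundamental group $\Z/2$, the two loops represent all homotopy classes. By Lemma 2.2, a small perturbation makes them avoid the nets with a syzygy, and it preserves transversality.
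\end{proof}

\section{Proof of Theorem 0.3 for $(n,p)=(22,24)$}

\begin{proof}[Proof of Theorem 0.3 for $(22,24)$]
Take a generic map $f:N\to P$ in the given homotopy class. Then $j^2f$ meets $Y$ only in $Y'$, and transversely, along a finite union $S$ of circles. We call $b$, or its net, \textit{degenerate} if $b(v,\cdot)=0$ for some nonzero $v\in K$. The degenerate nets form a surface in the Grassmannian of dimension $9$. So we may assume that none occurs along $S$. A vector $v\in K\cap TS$ satisfies $b(v,\cdot)=0$, because $df$ has constant rank along $S$. Hence $f|S$ is an immersion.

We first deform $f$ near a component $C$ of $S$. Choose a splitting
\[
f^*TP|_C=TC\oplus R\oplus Q,\qquad TC\oplus R=\operatorname{Im}df,
\]
where $R$ has rank $18$. A neighborhood of the zero section of $R\oplus Q$ is an immersed tubular neighborhood of $f|C$, and $f$ lifts to it near $C$. The projection of this lift to the total space of $R$ is a submersion, whose kernel along $C$ is $K$. We can therefore identify a neighborhood of $C$ in $N$ with a neighborhood of the zero section of $R\oplus K$ in such a way that
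\[
f(c,u,x)=(c,u,F(c,u,x)),\qquad c\in C,\ u\in R_c,\ x\in K_c,\ F(c,u,x)\in Q_c.
\]
Here $F$ and $dF$ vanish along $C$. Along $C$ put
\[
b=\partial_x^2F,\qquad t=\partial_x^3F,\qquad a=(\partial_u\partial_xF,\ \partial_u\partial_x^2F).
\]
Transversality to $Y'$ means that the homomorphism
\begin{equation}
\begin{gathered}
R\oplus K\longrightarrow\Hom(K,Q)\oplus\Hom(\operatorname{Ker}b,\operatorname{Cok}b),\\
(u,x)\longmapsto a(u)+\bigl(b(x,\cdot),\,t(x,\cdot,\cdot)\bigr)
\end{gathered}
\end{equation}
of bundles of rank $21$ is an isomorphism. Call a triple $(b,t,a)$ \textit{admissible} if $b$ is nondegenerate of rank $3$ and (8.1) is an isomorphism. For nondegenerate $b$ the map (8.1) is injective on $K$, whatever $t$ may be. The condition on $a$ is then that it induce an isomorphism of $R$ onto the quotient by $K$. So the admissible triples form a fiber bundle over the bundle of nondegenerate nets on $K$.

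A bundle of rank $3$ over a circle is the tensor product of $\R^3$ and a line bundle. This trivializes the bundle of nets on $K$, compatibly with the $GL(3)$-orbits. Hence the nets of $f$ along $C$ can be deformed into a loop as in Lemma 7.3. By general position the deformation avoids the degenerate nets. Lift it to a smooth homotopy $(b_\lambda,t_\lambda,a_\lambda)$, $0\leq\lambda\leq1$, of admissible triples along $C$ which starts at $(b,t,a)$. By adding to $F$ the corresponding polynomials in $(u,x)$, we obtain $F_\lambda$ and maps $f_\lambda$ near $C$ with these triples, where $f_0=f$.

Let $I_c$ be the ideal generated by the five components of $F_1(c,0,\cdot)$. The net of $b_1(c)$ has no syzygy, so it generates a hyperplane in the space of cubics. Two independent combinations of the components have order at least $3$, and $\mm^3\subset I_c$ unless both of their cubic parts lie in this hyperplane. This is a condition of codimension $2$ on $t_1(c)$. Since $C$ is a curve, a small change of $t_\lambda$ ensures that $\mm^3\subset I_c$ for all $c\in C$.

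We claim that the germ of $f_1$ at each $c\in C$ is stable. By (M2) and (2.1), it suffices to show that $(c,u,x)\mapsto j^2_xF_1$ is transverse to the orbit of $(0,b_1(c))$ in $J^2(3,5)$. By (8.1), the derivatives with respect to $u$ and $x$ span the normal space of the manifold $\{(0,b):\operatorname{rank}b=3\}$. Inside this manifold the orbits are the inverse images of the $GL(3)$-orbits of nets. By the choice of the loop, the derivative with respect to $c$ spans the normal space of the orbit in it. This proves the claim.

We do this for all components of $S$. The sections $j^2f_\lambda$ are transverse to $Y'$ along $S$. By compactness there is a closed tubular neighborhood $V$ of $S$ on which each of them meets $Y$ only along $S$. Since $\Omega(N,P)\to N$ is a fiber bundle, the homotopy $j^2f_\lambda|\partial V$ extends to a homotopy of sections of $\Omega(N,P)$ over $N\setminus\operatorname{Int}V$ which starts at $j^2f$. The resulting section for $\lambda=1$ lies in $\Omega(N,P)$ over $N\setminus S$ and is holonomic on $V$. Apply Lemma 7.2 to $N\setminus S$, relative to a smaller closed tubular neighborhood with $S$ removed. We obtain a smooth map $g:N\to P$ which is homotopic to $f$ and agrees with $f_1$ near $S$, and which satisfies $(j^2g)^{-1}(Y)=S$.

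Thus every germ of $g$ with $2$-jet in $Y$ is stable. Since $Y$ is closed and stability of germs is open, this property persists under small perturbations. Choose a perturbation $g'$ to which Lemma 2.1 applies, with $\Omega$ as in Lemma 7.1. For distinct points $x,x'\in N$, the conditions $j^2g'(x)\in Y$ and $g'(x)=g'(x')$ have codimension $21+24>2\cdot22$. By multijet transversality we may also assume that they are never satisfied together. Then a finite set of points with a common image under $g'$ either has all its jets in $\Omega$, or is a single point with jet in $Y$. So all the multigerms in (M3) are stable, and $g'$ is stable.
\end{proof}

\begin{proof}[Proof of Theorem 0.1]
Homotopic maps are bordant, so (1) implies (2). By Theorem 0.2 and (M3), (2) implies (3). By Mather's density theorem and Theorem 0.3, (3) implies (1).
\end{proof}

\end{document}
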